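# Exact Maximum Matching in General Graphs in Sublinear Distributed Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maximum matching is a basic problem of distributed graph algorithms. In the CONGEST model, the fastest known exact algorithm, due to Izumi, Kitamura and Yamaguchi, takes $\tilde O(n)$ rounds on $n$-vertex graphs. The best lower bound is $\tilde\Omega(\sqrt n+D)$, where $D$ is the hop-diameter. It has been open whether $o(n)$ rounds suffice when $D$ is small, even for bipartite graphs.

We show that they suffice for all graphs. Our randomized algorithm computes a maximum matching in $\tilde O(n^{1-c}D^{c})$ rounds, where $c=1/176$. We also find an augmenting path, or else the Gallai–Edmonds decomposition, in $\tilde O(n^{15/16}D^{1/16})$ rounds.

There are two technical ingredients. The first speeds up Edmonds' blossom search by jumps along paths that are extracted, on demand, from precomputed searches. The second performs polynomially many augmentations in about the time that one augmentation used to take.

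## 1 Introduction

### 1.1 Maximum Matching

We consider the maximum cardinality matching problem in the CONGEST model. The network is a connected undirected $n$-vertex graph $G=(V,E)$ of hop-diameter $D$. Its vertices have distinct $O(\log n)$-bit identifiers. In each synchronous round, a vertex may send $O(\log n)$ bits to each neighbor. At the end, each vertex must know its mate, if any, in a maximum matching of $G$.

Ahmadi, Kuhn and Oshman [AKO18] solved the bipartite case in $O(n\log n)$ rounds, and proved a lower bound of $\tilde\Omega(\sqrt n+D)$. For general graphs, Ahmadi and Kuhn [AK20] showed how to *verify* a maximum matching in $O(n)$ rounds. Kitamura and Izumi [KI22] computed one in $\tilde O(n^{3/2})$ rounds, and Izumi, Kitamura and Yamaguchi [IKY24] improved this to $\tilde O(n)$. (In these upper bounds $n$ can be replaced by the size of a maximum matching.)

Progress stopped at linear time. Blikstad et al. [BBEMN22] call closing the gap a "major open problem" already in the bipartite case. The authors of [IKY24] name sublinear time as a goal, and remark:

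> "no $o(n)$-round algorithm is known even for bipartite matchings."

We give such an algorithm for general graphs. With high probability (whp), it computes a maximum matching in
$$\tilde O\big(n^{175/176}D^{1/176}\big)$$
rounds (Theorem 6.2). This is a polynomial improvement whenever $D\le n^{1-\Omega(1)}$. We have not optimized the exponent, and a large gap to the lower bound remains.

### 1.2 Extensions and Applications

Given any matching, we can find an augmenting path, or determine that there is none, in $\tilde O(n^{15/16}D^{1/16})$ rounds (Theorem 4.4). This improves the worst-case verification bound of [AK20]. If the matching is maximum, we also obtain the Gallai–Edmonds decomposition, and hence a Tutte–Berge certificate.

A maximum matching and this decomposition immediately give a minimum edge cover. In bipartite graphs they also give a minimum vertex cover and a maximum independent set. So these problems too can be solved exactly in $\tilde O(n^{175/176}D^{1/176})$ rounds.

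### 1.3 Technical Overview

A matching that is $k$ edges short of maximum has an augmenting path of length $\ell=O(n/k)$, and [IKY24] find one in $\tilde O(\ell)$ rounds. Linear time arises twice. The last path may have length $\Theta(n)$. Also, for every $k$, halving $k$ costs about $k\ell\approx n$ rounds.

**One long path.** Hop-limited paths between sampled vertices cannot simply be concatenated, because the result need not be a simple alternating path. However, a path that starts in a blossom always helps Edmonds' search, provided that it avoids one edge: the matching edge at the base of that blossom. This edge is not known in advance.

We therefore precompute two searches backwards from each sampled vertex. A long one, computed once, supplies paths that start at the base itself. A short one, recomputed periodically, avoids all old bases. Paths are extracted only when they are needed, and the vertices that they skip are filled in by shallow explorations.

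**Many paths.** Suppose that the next $p$ augmenting paths have nearly equal lengths. After contracting the blossoms that form early enough, the graph is nearly layered. The relevant Pfaffians can then be computed to low precision by pipelining. We use them to fix the edges on which a solution crosses a few random layers, and we solve the bands between these layers in parallel. If instead the lengths differ substantially, then $p$ ordinary augmentations substantially lengthen the shortest augmenting path. This cannot happen often.

### 1.4 Related Work

For sparse bipartite graphs with $m$ edges, the flow algorithm of Forster et al. [FGLPSY21] takes $m^{3/7+o(1)}(\sqrt nD^{1/4}+D)$ rounds. For general graphs, a $(1-\epsilon)$-approximation in $\mathrm{poly}(\log n,1/\epsilon)$ rounds was obtained in [FMU22], and the dependence on $\epsilon$ was reduced to $\epsilon^{-4}$ in [IKY25]. Faster sequential algorithms have recently been announced [OAI26, LLZ26]. We do not use them.

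Several of our techniques have earlier sources. Hitting long paths by a random skeleton is due to Ullman and Yannakakis [UY91]. Elkin [Elk17] combined precomputed shortcuts with hop-limited explorations made on the fly, so that the skeleton graph is never built. Section 4 has this pattern too. The timed search of Section 2 is that of Micali and Vazirani [MV80], analyzed by duality as in Gabow [Gab17]. Representing it by a tree and ranked non-tree edges follows [KI22, IKY24]. Random Tutte matrices and isolation are from [Lov79, MVV87], and our propagation of vectors resembles network coding [CLL13].

### 1.5 Structure of the Paper

Section 2 treats alternating distances. Section 3 implements the operations of Edmonds' search, and Section 4 uses them to find one augmenting path. Section 5 performs many augmentations at once. Section 6 combines the two algorithms. Two proofs are deferred to Appendix A.

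## 2 Computing Alternating Distances

Fix a matching $M$, and write $v'$ for the mate of $v$. Paths are simple. The *length* of an alternating path is its number of $M$-edges. An *even path* is an alternating path that starts at a free vertex and has an even number of edges. Let $e(v)$ be the least length of an even path to $v$, and $L(M)$ the least length of an augmenting path. Both may be infinite.

The *deficit* of $M$ is the maximum matching size minus $|M|$. A matching of deficit $k$ has $k$ disjoint augmenting paths, and augmenting along a shortest path does not decrease $L$ [HK73].

Put $S=\sqrt{nD}$. Let $\mathrm{Geom}(\eta)$ take each value $j\ge0$ with probability $\eta(1-\eta)^j$. We use the following known results. The randomized ones hold whp.

- **(T1)** In $\tilde O(\sqrt n+D)$ rounds one can find the components of a subgraph, root a forest, and compute sums or minima over all components, subtrees and root paths [KP98, GZ22]. Doing so $O(\log n)$ times gives a centroid decomposition of a forest.
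- **(T2)** Directed single-source distances, for polynomially bounded nonnegative integer weights, can be computed in $\tilde O(S)$ rounds [FN18].
- **(T3)** If $L(M)\le\ell$, a nonempty set of disjoint augmenting paths of length at most $\ell$ can be found in $\tilde O(\ell)$ rounds [IKY24, building on AK20]. In a graph of diameter $\tilde O(\ell)$, binary search therefore finds a shortest one, or finds that $L(M)>\ell$, in $\tilde O(\ell)$ rounds.
- **(T4)** A $(1-\epsilon)$-approximate maximum matching can be found in $\tilde O(\epsilon^{-4})$ rounds [IKY25].
- **(T5)** In $\tilde O(\ell)$ rounds, $V$ can be partitioned into clusters of strong diameter $O(\ell\log n)$, so that each edge is cut with probability at most $1/\ell$ [MPX13].
- **(T6)** Independent algorithms that take at most $t$ rounds each, and together send at most $m$ messages over any edge, can be run together in $\tilde O(t+m)$ rounds [Gha15].

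### 2.1 Pipelined Pfaffians

Let the non-matching edges have integer weights $w\ge0$. A *height function of range $\Pi$* is a map $\pi:V\to\{-\Pi,\dots,\Pi\}$ such that $\pi(v')=-\pi(v)$ for every matched $v$, and
$$w(uv)\ \ge\ 1+\pi(u)+\pi(v)\qquad\text{for every }uv\notin M. \tag{1}$$
Summing (1) shows that every alternating cycle has positive weight.

A *$q$-solution* is a matching that covers all $M$-matched vertices and exactly $q$ free vertices. Its weight is the total weight of its edges outside $M$.

**Lemma 2.1.** *The following hold whp, for any polynomially bounded $J\ge1$.*

*(a) In $O(J)$ rounds every vertex $v$ learns whether $e(v)\le J$, and if so it learns $e(v)$. An edge carries more than $O(1)$ messages only if it has an end $v$ with $e(v)\le J$.*

*(b) Given a height function of range $\Pi$ and an even $q$, one can decide in $O(\Pi+q^2J+D)$ rounds whether some $q$-solution has weight at most $J$. If so, every non-matching edge learns whether it lies in some minimum-weight $q$-solution.*

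**Proof.** Give each free vertex $f$ a new mate $f'$ of height $-\pi(f)$, simulated by $f$. Add $q$ *terminals*, each joined to all the vertices $f'$ by edges of weight zero. Perfect matchings of this graph correspond to $q$-solutions.

Work over a field of characteristic 2 and sufficiently large polynomial size. In the Tutte matrix, give matching edges the entry 1. Give any other edge $uv$ the entry $\xi_{uv}x^{w(uv)}$, where $\xi_{uv}$ is random. Write the matrix as $\left(\begin{smallmatrix}A&C\\C^{T}&0\end{smallmatrix}\right)$, with the terminals last.

The Pfaffian is a sum over perfect matchings, and different matchings give different monomials in the $\xi$'s. By the Schwartz–Zippel lemma, whp its lowest power of $x$ is the minimum weight of a perfect matching. The same holds for each subgraph considered below.

Alternating cycles have positive weight, so $\mathrm{Pf}A\equiv1\pmod x$, and $A$ is invertible over power series. Let $Y=A^{-1}C$, with rows $Y_v$, and let $\Sigma=C^TY$. Row $v$ of the equation $AY=C$ reads
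$$Y_{v'}=C_v+\sum_{u:\ uv\in E\setminus M}\xi_{uv}x^{w(uv)}Y_u .$$
For $0\le j\le J$, compute coefficient $j$ of entry $i$ of $Y_v$ at step $\Pi+\pi(v)+j+(i-1)(J+1)$. By (1), it depends only on coefficients from earlier steps. Each vertex produces at most one field element per step, and a step takes $O(1)$ rounds. So $Y\bmod x^{J+1}$ is computed in $O(\Pi+qJ)$ rounds. Zeros are not sent.

For (a), take $q=1$, unit weights and zero heights. Then $Y_v\,\mathrm{Pf}A$ is the Pfaffian of the graph without $v$, so the lowest power of $x$ in $Y_v$ is $e(v)$.

For (b), sum and broadcast $\Sigma\bmod x^{J+1}$ over a BFS tree. The full Pfaffian equals $\mathrm{Pf}A\cdot\mathrm{Pf}\,\Sigma$. This reveals the optimum weight $j^*$, if $j^*\le J$.

Deleting $u$ and $v$ is equivalent to attaching a pendant terminal to each. Hence the perfect matchings that contain $uv$ sum to
$$A_{uv}\,\mathrm{Pf}A\cdot\big((A^{-1})_{uv}\,\mathrm{Pf}\,\Sigma+\mathrm{Pf}\,\Sigma_{uv}\big),$$
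where $\Sigma_{uv}$ is $\Sigma$ bordered by $Y_u$, $Y_v$ and a zero $2\times2$ block. Now $A_{uv}(A^{-1})_{uv}\mathrm{Pf}A$ sums the perfect matchings that contain $uv$ in the graph without terminals, so it is divisible by $x$. Thus the first term vanishes modulo $x^{j^*+1}$.

It follows that $uv$ lies in an optimum exactly when $A_{uv}\mathrm{Pf}\,\Sigma_{uv}$ has a nonzero coefficient at $x^{j^*}$. The ends of the edge test this locally. ∎

### 2.2 The Timed Search

A *state* of Edmonds' search [Edm65] consists of a set $Z$ of *reached* vertices, a forest $F$ that spans $Z$, and disjoint subsets of $Z$ called *blossoms*. Vertices in blossoms are *outer*. The other reached vertices are *inner*. Initially the free vertices are reached, and each is a root and a blossom. There are two kinds of steps.

- A *grow step* uses an edge $ua$, with $u$ outer and $a$ unreached. It adds $ua$ and $aa'$ to $F$. Then $a$ is inner and $\{a'\}$ is a blossom.
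- A *bridge step* uses an edge between two different blossoms, called a *bridge*. If its ends are in different trees, the search *stops*. Otherwise all blossoms and inner vertices on the $F$-path between its ends merge into one blossom.

We recall the standard facts. Each blossom $B$ spans a subtree of $F$. Its top vertex, the *base*, is its only vertex not matched within $B$. The inner vertices are the mates of the non-free bases. The sets merged by a bridge step form an odd cycle.

Hence, for every $x\in B$, the set $B-x$ has a *canonical* perfect matching. It consists of tree edges and bridges, and has $(|B_1|-1)/2$ edges in every earlier blossom $B_1\subseteq B$. Every outer vertex is the end of an even path inside $Z$, and a stop yields an augmenting path.

The *timed search* gives every free vertex the label $d=0$. At time $\tau=0,1,\dots$ it does the following.

1. While possible, it makes a grow step on an edge $ua$ with $2d(u)+1=\tau$, and sets $d(a')=d(u)+1$.
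2. While possible, it makes a bridge step on an edge $uv$ with $d(u)+d(v)=\tau$. Each vertex $a$ that turns outer gets $d(a)=\tau+1-d(a')$.

Consider the state just before time $T$. Give each inner vertex $a$ the provisional label $T+1-d(a')$, and each unreached vertex the provisional label $(T+1)/2$. Let $t(uv)$ be the time at which $u$ and $v$ entered a common blossom, or $T$ if they have not done so. Put
$$c(uv)=d(u)+d(v)-t(uv).$$
For a matching $N$, let $d(N)$ be the sum of the labels of the vertices that it covers. Let $\delta_t(N)$ be the number of $M$-edges minus the number of $N$-edges inside the blossoms present at the end of time $t$. Clearly $\delta_t(N)\ge0$.

The proof of the next lemma is in Appendix A.

**Lemma 2.2.** *Let $T\le L(M)$. The timed search does not stop before time $T$, and just before this time the following hold.*

*(a) On matching edges $c=1$. On other edges $c\ge0$, with equality on tree edges and bridges.*

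*(b) Every matching $N$ satisfies*
$$|M\setminus N|=T(|N|-|M|)+c(N\setminus M)+\sum_{t<T}\delta_t(N)+d(M)-d(N). \tag{2}$$

*(c) Every vertex has $e(v)\ge d(v)$, with equality if it is outer. A blossom contains an alternating path of tree edges and bridges, with exactly $2(d(x)-d(b))$ edges, from its base $b$ to any of its vertices $x$.*

*(d) A matched vertex $v$ is reached iff $\min\{e(v),e(v')\}\le T/2$. It is outer iff $e(v)\le T/2$ or $e(v)+e(v')\le T$. The blossoms are the components formed on the outer vertices by the matching edges and the edges with $e(u)+e(v)<T$.*

*(e) From the values $e(v)$ that are at most $T$, the vertices can compute in $O(1)$ rounds a schedule for a run up to this moment.*

Here a *schedule* is a list of grow steps and non-tree edges, ordered by locally known $O(\log n)$-bit *ranks*. Each grow step must be legal at its turn. Each listed edge must have two outer ends at its turn. It is used as a bridge if they lie in different blossoms, and is skipped otherwise.

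## 3 Implementing Edmonds' Search

The procedures of this section apply to a search in any subgraph of $G$, with all of $G$ used for communication. Their guarantees are stated for the case that the search does not stop.

A state is *closed* if no edge joins two different blossoms. A blossom is *live* if it has an unreached neighbor. A *gap* of an alternating path is a maximal subpath of unreached vertices. Its *ends* are the one or two reached vertices next to it on the path. A *lead* is an alternating path that starts at an outer vertex, has all its other vertices unreached, and finishes with a matching edge.

**Lemma 3.1.** *In a closed state, let $Q$ be an alternating path that starts in a blossom $B$ with a non-matching edge, and does not use the matching edge at the base of $B$. Suppose that no gap of $Q$ has its ends in two different blossoms. Then every reached vertex at even distance along $Q$ is outer. Also, $Q$ first enters any blossom other than $B$ through the matching edge at its base.*

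**Proof.** We use induction along $Q$. Let $x$ be a vertex at even distance, in a blossom $B_x$, and let $y$ be the next reached vertex. It is at odd distance, and is joined to $x$ by an edge or a gap. So $y$ is inner or lies in $B_x$.

If $Q$ continues, it continues to $y'$. If $y$ is inner, then $y'$ is a base, entered by its matching edge. If $y\in B_x$, then $y'\in B_x$, because the matching edge at the base of $B_x$ is forbidden or has already been used. ∎

Consequently, in a closed state, $G[Z]$ has no augmenting path, and *every even path inside $Z$ ends at an outer vertex*.

### 3.1 Closing, Extracting and Growing

We store $F$ and the ranks of the bridges. Later schedules get larger ranks.

A whole schedule can be executed in $\tilde O(S)$ rounds, as follows. If some listed edge joins different trees, the search stops at the first one, and later entries are dropped. A tree edge enters a blossom at the least rank of a listed edge whose $F$-path contains it. Each $F$-path is the union of two paths towards a centroid, so (T1) computes all these minima. In the same way, a listed edge learns whether it is skipped: this happens iff no tree edge on its path has its rank. The blossoms at any given rank are then components of tree edges.

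**Lemma 3.2.** *A procedure CLOSE takes any state to a closed state by bridge steps, in $\tilde O(S)$ rounds.*

**Proof.** We work in iterations. Let $X$ be the set of outer vertices at the start of an iteration. Form a digraph with a node $v$ for each $v\in Z$, and a node $(v,j)$ for each level $j$ of a centroid decomposition of $F$. The node $(v,j)$ has an arc to $v$. It also has an arc to $(u,j)$, where $u$ is the next vertex towards the level-$j$ centroid of $v$.

For each non-tree edge $uv$ within one tree, with $u\in X$, add arcs from $v$ to $(u,j)$ and $(v,j)$. Here $j$ is the level of the highest centroid on the $F$-path between $u$ and $v$. These arcs lead to exactly the vertices of that path.

The network simulates this digraph with logarithmic overhead. Compute the distances from $X$ by (T2). Schedule all non-tree edges $uv$ with $u\in X$ and $v$ reachable, in order of the distance of $v$. This is legal, since a reachable vertex outside $X$ lies on the $F$-path of an earlier edge. Afterwards the outer vertices are exactly the reachable ones. So both ends of any edge between different blossoms have turned outer in this iteration.

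In the next iteration, each bridge is either such an edge, or has an end that turned outer earlier in that iteration. Thus every blossom that changes contains two blossoms that changed in the preceding iteration. After $O(\log n)$ iterations nothing changes. ∎

The proof of the following lemma is in Appendix A.

**Lemma 3.3.** *Given a stored state and an outer vertex $x$, an even path to $x$ can be marked whp in $\tilde O(\sqrt{nS})$ rounds.*

We next define GROW($T$), for $T\ge2$, on a closed state. Consider the *auxiliary graph* on the unreached vertices and a single free vertex $\rho$. Join $\rho$ to every unreached vertex $a$ that has an outer neighbor. Let the edge $\rho a$ stand for one fixed edge from $a$ to such a neighbor.

Compute a schedule for the timed search in this graph, up to just before time $T$. To do so, apply Lemma 2.1(a) with $J=\lfloor T/2\rfloor$ to find the vertices that are reached. Apply it again with $J=T$ to these vertices only, and use Lemma 2.2(e). The vertex $\rho$ needs no processor, since it only sends a constant.

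Execute the same schedule in the real state, and then run CLOSE. The schedule is legal by induction, because the real and auxiliary tree paths of a listed edge contain the same new vertices. GROW($T$) takes $\tilde O(T+S)$ rounds. It reaches exactly the vertices on leads of length at most $T/2$.

### 3.2 Filling Gaps

A gap with two inner ends is not a lead. To reach such gaps we repeat a procedure several times, undoing growth that might obstruct it.

Let $\mathcal A$ be a procedure that continues the search from a closed state to a closed state, and let $r=\lfloor\log_2n\rfloor+1$. REPEAT($\mathcal A$) records the current reached set $Z^\circ$ and runs $\mathcal A$ a total of $r$ times. Between consecutive runs it *rolls back*: it keeps only $Z^\circ$ and the blossoms that meet $Z^\circ$.

The kept set is closed under ancestors and mates, and contains all the bridges that built its blossoms. So it forms a closed state.

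**Lemma 3.4.** *Let $P$ be an even or augmenting path. Suppose that each run of $\mathcal A$ reaches all subpaths of $P$, in either direction, that are leads of length at most $h$ when the run starts. Then after REPEAT($\mathcal A$), either all of $P$ is reached, or at least $h$ matching edges are reached in an original gap of $P$ of length more than $h$.*

**Proof.** Here gaps are taken with respect to $Z^\circ$. At the start of each run, all reached vertices outside $Z^\circ$ are outer. So if a gap then has an outer end, each of its first $h$ matching edges from that end is already reached or lies on a lead of length at most $h$. The run reaches all of them.

Outer vertices of $Z^\circ$ stay outer. Hence, if a gap longer than $h$ has an outer end at the start of any run, the last run gives the second alternative. Assume that this does not happen.

Consider an imaginary search in $G[Z^\circ]\cup P$, from the same initial state. In each iteration it grows along every gap that has an outer end, and then makes bridge steps until it is closed. We claim that everything it reaches in $i$ iterations is reached after run $i$. This follows by induction: a vertex that is outer in the imaginary search has an even path inside the real reached set, and so is outer in the real state. For the same reason the imaginary search does not stop.

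In an iteration, first close the gaps whose two ends lie in one blossom. This turns no vertex of $Z^\circ$ outer. Every other bridge either closes a gap between two different live blossoms, or has an end in $Z^\circ$ that turned outer earlier in the iteration.

A blossom that is live after the iteration contains a vertex of $Z^\circ$ that has just turned outer. It therefore contains two previously live blossoms. So after $r$ iterations no blossom is live. By Lemma 3.1, the first unreached vertex of $P$ would follow an outer vertex. Hence there is none. ∎

Define FILL($h$) to be REPEAT(GROW($2h$)). It takes $\tilde O(h+S)$ rounds, and Lemma 3.4 applies to it for every $P$.

### 3.3 Reducing the Number of Live Blossoms

THIN($h$) runs GROW($T$) $r$ times without rolling back, each time with a fresh $T=2+\mathrm{Geom}(1/h)$. It takes $\tilde O(h+S)$ rounds whp.

**Lemma 3.5.** *Suppose that a search calls THIN($h$) any number of times, and never rolls back vertices reached by these calls. The number of live blossoms left by a call, summed over all calls, has expectation $O(n\log n/h)$.*

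**Proof.** Consider one GROW($T$) that starts with $\lambda$ live blossoms. Call a newly reached vertex $x$ *pending* if it is outer in the auxiliary search and $2d(x)\ge T-1$. Let $\nu$ be the number of blossoms that contain a pending vertex just before CLOSE. Call a blossom *charged* if it contains a pending vertex or two of the $\lambda$ old live blossoms.

Before CLOSE, an old inner vertex can turn outer only through a bridge between branches that hang from different old blossoms. So it lies in a charged blossom.

Now consider an edge between different blossoms, neither end of which is an old inner vertex. Since the old state was closed, it corresponds to an auxiliary edge. If that edge joins different auxiliary blossoms, it has a pending end by Lemma 2.2(a). Otherwise it lies in the auxiliary blossom of $\rho$, and each of its two real blossoms contains an old live blossom. It follows by induction that every bridge step of CLOSE creates a charged blossom.

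By Lemma 2.2(a), an outer vertex that still has an unreached neighbor is pending, or is an old inner vertex, or turned outer during CLOSE. So all live blossoms are charged, and there are at most $\lambda/2+\nu$ of them. After $r$ runs, their number is therefore at most the sum of the $r$ values of $\nu$.

It remains to bound $\nu$. Let $\tau_y\ge1$ be the time at which the untruncated auxiliary search reaches $y$. Let a blossom $B$ contain a pending vertex $x$, whose auxiliary blossom has base $b$. By Lemma 2.2(c), $B$ has at least $2d(x)-2d(b)$ new vertices. Every new vertex $y\in B$ has $\tau_y\ge2d(b)-1$, so this number is at least $T-2-\tau_y$. Hence
$$\nu\le\sum_{y:\ \tau_y<T}\frac1{\max\{1,\,T-2-\tau_y\}}.$$
Given that $T>\tau_y$, the variable $T-\tau_y-1$ is distributed as $\mathrm{Geom}(1/h)$. So the expected contribution of $y$ is $O(\log n/h)$ times the probability that this run reaches $y$. Each vertex is reached by at most one such run. ∎

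## 4 Computing an Augmenting Path

Let $K=(n/D)^{1/16}$, so that $S=n/K^8$. Let $H_i=\lceil n/K^i\rceil$ for $i=1,2,3$.

For the analysis, fix a family $\mathcal P$ of paths. If $M$ is not maximum, $\mathcal P$ consists of one augmenting path. Otherwise it has one even path to every vertex $v$ with $e(v)<\infty$.

Sample each matching edge with probability $\min\{1,C\ln n/H_3\}$, for a large constant $C$. The ends of the sampled edges are the *skeleton vertices*. Whp there are $\tilde O(K^3)$ of them, and any $H_3$ consecutive matching edges of a path in $\mathcal P$ include a sampled one. We condition on these events.

Let $U$ be a union of matching edges, and let $v\in U$. A *probe of radius $R$ from $v$ in $U$* is a search state in $G[U-v']$, where $v$ is the only free vertex, in which every vertex with an even path of length at most $R$ is outer.

**Lemma 4.1.** *For $R\ge S$, probes of radius $R$ from all skeleton vertices in $U$ can be computed in $\tilde O(R+K^3\sqrt{RS})$ rounds.*

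**Proof.** Let $h=\lceil\sqrt{RS}\rceil$. Each probe runs FILL($h$) $\lceil R/h\rceil$ times. By Lemma 3.4, each call reaches all of a given even path, or $h$ more of its matching edges. So the result is a probe, and it takes $\tilde O(R)$ rounds.

Outside the calls to Lemma 2.1(a), a probe uses $\tilde O(RS/h)=\tilde O(h)$ rounds. Such a call sends more than $O(1)$ messages over an edge only if the current GROW reaches one of its ends. A vertex reached in any run of a FILL is also reached in its last run. Indeed, the start of its lead stays outer, and any vertex of that lead that survives a rollback is outer.

So each edge is heavily used in at most two FILLs, and it carries $\tilde O(h)$ messages per probe. Now apply (T6). ∎

**The algorithm.** We first compute the *long probes*, of radius $2H_1$, in the set of all matched vertices. We then start the main search, run CLOSE, and proceed in *phases*.

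A phase records the current reached set as $Z_0$, and computes the *short probes*, of radius $H_2$, in $V\setminus Z_0$. It then runs *blocks*. A block consists of THIN($H_3$) followed by REPEAT(JUMP), where JUMP is defined below. If $|Z\setminus Z_0|>H_1$ after some JUMP, the block is abandoned without a rollback, and a new phase begins. The algorithm ends when the search stops, or when a block leaves no live blossom.

Let $v$ be an unreached skeleton vertex. A *candidate* for $v$ is one of the following.

- A base $b\notin Z_0$ such that $b'$ is outer in the long probe from $v$.
- An edge $zy$, where $z$ lies in a blossom whose base is in $Z_0$, and $y$ is unreached and is outer in the short probe from $v$.

Given a candidate, Lemma 3.3 applied to the probe yields a path $Q$ that ends with the edge $vv'$. In the first case, extract an even path from $v$ to $b'$, drop $b'$, reverse it, and append $v'$. In the second case, extract an even path from $v$ to $y$, form the walk $z,y,\dots,v,v'$, and keep its part from the last vertex that lies in the blossom of $z$.

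In both cases $Q$ starts in a blossom with a non-matching edge, and avoids the matching edge at its base. In the second case this is because that edge, if it exists, lies in $Z_0$.

JUMP has three steps.

1. Consider the skeleton vertices $v$ in turn. While $v$ is unreached, has no *route*, and has a candidate, extract a path $Q$ as above.
   - If a gap of $Q$ joins two different blossoms, grow along this gap, use its last edge as a bridge, and run CLOSE. We call this a *merge*.
   - Otherwise, by Lemma 3.1, the last gap of $Q$ together with its end is a lead. Record it as the route of $v$ for the rest of the block.
2. For each route recorded in this block, apply REPEAT to the following procedure: grow along each gap of the route that has an outer end, and run CLOSE.
3. Run FILL($H_3$).

A merge absorbs its entire gap into an existing blossom. So Step 1 adds only outer vertices, and they survive all rollbacks of the block. Hence every route extends an even path whose other vertices stay reached. By Lemma 3.4 with $h=n$, Step 2 reaches all the routes.

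**Lemma 4.2.** *Suppose that $|Z\setminus Z_0|\le H_1$ after a JUMP. Then this JUMP reaches every lead of length at most $H_2$ that is a subpath of a path in $\mathcal P$.*

**Proof.** Let $vv'$ be a sampled edge of the lead, with $v$ first. Suppose that Step 1 finishes with $v$ while $v$ is unreached and has no route. Let $z$ be the last vertex before $v$ on the lead that is reached at this moment. It is outer. Let $B$ be its blossom, and $b$ the base of $B$.

If $b\in Z_0$, let $y$ follow $z$ on the lead. The reversed lead is an even path from $v$ to $y$ of length at most $H_2$, and it avoids $Z_0$ and $v'$. So $zy$ is a candidate.

If $b\notin Z_0$, then $B$ avoids $Z_0$, because $Z_0$ is closed under ancestors. Thus $|B|\le H_1$. Follow the lead backwards from $v$ to $z$, cross $B$ to $b$, and take the edge $bb'$. This is an even path from $v$ of length at most $2H_1$. So $b$ is a candidate.

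Both cases contradict the end of the loop for $v$. Hence all sampled edges of the lead are reached after Step 2. Prefix the lead by an even path inside the set that was reached when the JUMP began. All gaps of the resulting path are shorter than $H_3$. By Lemma 3.4, Step 3 reaches the whole path. ∎

**Lemma 4.3.** *There are $O(K)$ phases and $O(K^2)$ blocks. The expected number of extracted paths is $\tilde O(K^3)$.*

**Proof.** Every phase but the last permanently reaches more than $H_1$ vertices. By Lemmas 4.2 and 3.4, a completed block either reaches $H_2$ new matching edges, or leaves all the paths of $\mathcal P$ inside $Z$. The latter is impossible if $\mathcal P$ is an augmenting path. Otherwise it means that no blossom is live, and the algorithm ends. This bounds the numbers of phases and blocks.

A vertex that gets a route is permanently reached when its block ends. So there are $\tilde O(K^3)$ routes. Every other extraction causes a merge. A merge joins two live blossoms, and the ensuing CLOSE only enlarges the resulting blossom. So each merge decreases the number of live blossoms.

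Suppose that THIN leaves the reached set $Z^\circ$ and $\lambda$ live blossoms. We claim that every JUMP of this block starts with at most $\lambda$ live blossoms. At that moment every blossom meets $Z^\circ$. An unchanged blossom is live only if it was live before.

For a changed blossom, consider the first step of its construction in this REPEAT whose $F$-path meets $Z^\circ$. The bridge has an end outside $Z^\circ$, since the state on $Z^\circ$ was closed. So its $F$-path enters $Z^\circ$ at one of the $\lambda$ live blossoms. This proves the claim.

Thus the block has at most $r\lambda$ merges. By Lemma 3.5, the expected total is $\tilde O(n/H_3)=\tilde O(K^3)$. ∎

Up to polylogarithmic factors, the costs are as follows.

| Task | Number of times | Rounds each |
|---|---|---|
| Long probes | $1$ | $H_1+K^3\sqrt{H_1S}=O(n/K)$ |
| Short probes | $K$ | $H_2+K^3\sqrt{H_2S}=O(n/K^2)$ |
| THIN and FILL | $K^2$ | $H_3+S=O(n/K^3)$ |
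| Extracting and processing a path | $K^3$ | $\sqrt{nS}=n/K^4$ |
| Looking for a candidate | $K^5$ | $D=n/K^{16}$ |

The expected total is $\tilde O(n/K)$. We cut an execution off at a constant multiple of this bound, and restart it up to $O(\log n)$ times.

If the search stops, Lemma 3.3 gives even paths to the two ends of the last bridge. They lie in different trees, and so form an augmenting path with the bridge. Otherwise the final state is closed and has no live blossom. Then $M$ is maximum, and the outer, inner and unreached vertices form the Gallai–Edmonds decomposition [Edm65]. We have proved the following.

**Theorem 4.4.** *Given a matching $M$ of $G$, whp, in $\tilde O(n^{15/16}D^{1/16})$ rounds one can either find an augmenting path, or determine that $M$ is maximum and compute the Gallai–Edmonds decomposition.*

## 5 Multiple Augmentations

In this section $p$ and $\ell$ are integers with $p\ge C\log n$ and $\ell\ge p^{24}$, for a large constant $C$. The graph has diameter $\tilde O(\ell)$, and $L=L(M)\le\ell$. Put
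$$W=\lfloor \ell/(16p^7)\rfloor,\qquad f(j)=\min\{|M\setminus N| : N\text{ is a matching with }|M|+j\text{ edges}\}.$$
If $f(j)$ is finite, it is attained by flipping $j$ disjoint augmenting paths. Our goal is to attain $f(p)$ up to an additive $W/p^2$, provided that $f(p)\le pL+W$.

### 5.1 Removing the Blossoms

Let $T=\max\{0,L-W\}$, and take the timed search just before time $T$. Lemmas 2.1(a) and 2.2(d) give its labels and blossoms in $O(\ell)$ rounds. Build a BFS tree in each blossom from its base $b$. By Lemma 2.2(c), a vertex $x$ of the blossom has depth at most $2(d(x)-d(b))$.

We define a graph $\hat G$ with a matching $\hat M$. Edges that are not inside a blossom are kept, and the non-matching ones get weight $w=2c$. Edges inside blossoms are deleted. For every non-base vertex $x$ of a blossom we add a vertex $x^*$, simulated by $x$. It is matched to $x$, and is joined to the BFS parent of $x$ by an edge of weight zero.

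A matching that covers the starred vertices of a blossom uses them on all but one of its original vertices, and any vertex can be the one left over. So the blossom behaves as a single vertex.

Put $\pi(v)=2d(v)-T-1$ if $v$ is a base or is not outer. For any other vertex $x$ of a blossom with base $b$, put $\pi(x)=\pi(b)+\mathrm{depth}(x)$ and $\pi(x^*)=-\pi(x)$. Then $\pi(v)\le2d(v)-T-1$ for all original vertices. By Lemma 2.2(a), $\pi$ is a height function of range $\ell+1$.

Let $\mathrm{OPT}$ be the minimum weight of a $2p$-solution in $\hat G$.

**Lemma 5.1.** *If $f(p)\le pL+W$, then $\mathrm{OPT}\le2(f(p)-pT)\le4pW$. Any $2p$-solution of weight $\omega$ can be turned, in $\tilde O(\ell)$ rounds, into a matching $N$ with $|N|=|M|+p$ and $|M\setminus N|\le pT+\omega/2$.*

**Proof.** Let $N$ attain $f(p)$ and cover all $M$-matched vertices. Then $d(N)=d(M)$. Suppose that $T>0$. Applying (2) just before time $L$ gives $\sum_{t<L}\delta_t(N)\le W$. So $\delta_t(N)=0$ for one of the $W+1$ values $t\in[T-1,L-1]$.

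Inside each blossom of that time, replace $N$ by the canonical matching that misses the same vertex. No term of (2) increases. So $N$ remains optimal, and now $\delta_{T-1}(N)=0$. If $T=0$, all blossoms are singletons and no change is needed.

The edges of $N$ outside the blossoms now extend to a $2p$-solution of $\hat G$. By (2), its weight is at most $2(f(p)-pT)\le2(p+1)W\le 4pW$.

Conversely, take a solution of weight $\omega$, and replace each gadget by the canonical matching that misses its leftover vertex $x$. By (2), the result has $|M\setminus N|=pT+\omega/2$. It is at least as good to flip a shortest even alternating path from the base to $x$ within the blossom. We find these paths by (T3), after attaching a pendant free vertex to $x$. The blossoms are disjoint and have diameter $O(\ell)$, so they are handled in parallel. ∎

### 5.2 Solving the Layered Problem

We need a form of the isolation lemma [MVV87] that depends on the size of a solution rather than on the number of edges.

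**Lemma 5.2.** *Consider a nonempty family of sets, with integer element weights. Subtract independent $\mathrm{Geom}(\eta)$ variables, where $\eta\le1/2$, from the weights of certain marked elements. Let $I$ be the number of marked elements that lie in all minimum-weight sets. The expected number of marked elements that lie in some but not all of these sets is at most $2\eta\,\mathbb E[I]$.*

**Proof.** Fix all the variables except the variable $\gamma$ of one element. There is a threshold $\theta$, possibly infinite, such that the element is in all optima if $\gamma>\theta$, and in none if $\gamma<\theta$. We have $\Pr[\gamma=\theta]\le2\eta\Pr[\gamma>\theta]$. Sum over the marked elements. ∎

**Lemma 5.3.** *If $\mathrm{OPT}\le4pW$, then a $2p$-solution of weight at most $\mathrm{OPT}+2W/p^2$ can be found whp in $\tilde O(\ell)$ rounds.*

**Proof.** We describe a trial that succeeds with constant probability. We run $O(\log n)$ trials with a time limit, and keep the lightest valid output.

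*Bands.* Let $\beta=16pW=\Theta(\ell/p^6)$. Choose $\theta$ uniformly from $\{\frac12,\frac32,\dots,\beta-\frac12\}$. The *thresholds* $\pm(\theta+i\beta)$, for $i\ge0$, cut the range of heights into $O(p^6)$ intervals of width at most $2\beta$. A *band* is the set of vertices whose heights lie in one interval or in its mirror image. Mates are in the same band.

View a non-matching edge, traversed from $u$ to $v$, as a move from $\pi(u)$ to $-\pi(v)$. Along an alternating path, each move starts where the previous one ended. By (1), the move rises by at least $1-w(uv)$. Call the edge *forward* if the move crosses a threshold upwards, *backward* if it crosses one downwards, and *neutral* otherwise. By symmetry this does not depend on the direction of traversal. A neutral edge lies within a band.

An edge $uv$ is backward with probability at most $w(uv)/\beta$. So with probability at least $3/4$, a fixed optimal solution has no backward edge. Assume this, and delete all backward edges.

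*Edges between bands.* Mark the forward edges and the edges at free vertices. An alternating path now crosses each threshold at most once, and an alternating cycle crosses none. So every $2p$-solution has at most $s=O(p^7)$ marked edges.

Add $\Gamma-\mathrm{Geom}(1/(16s))$ independently to the weight of each marked edge. Here $\Gamma=O(s\log n)$ is chosen so that whp all the additions are positive. By Lemma 5.2, with probability at least $7/8$ all perturbed optima have the same set $E^*$ of marked edges. Our assumptions on $p$ and $\ell$ give
$$s\Gamma=O(p^{14}\log n)\le W/p^2 .$$
So the perturbed optimum is at most $\mathrm{OPT}+W/p^2\le8pW$. Lemma 2.1(b), with $q=2p$ and $J=8pW$, finds $E^*$ in $\tilde O(\ell+p^3W)=\tilde O(\ell)$ rounds.

Fix a perturbed optimum $N^*$ for the analysis. Since alternating cycles have positive weight, $N^*$ differs from $\hat M$ by $p$ augmenting paths. Put $E^*$ into the output. Then delete its ends, the other free vertices, and all marked edges.

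The bands are now disconnected from each other, and $N^*$ gives a perfect matching of each. Each of the $p$ paths visits each interval at most once. So the restriction of $\hat M$ leaves $O(p)$ vertices of a band free. Also, the number of moves of a path within an interval is at most $2\beta$ plus their weight. So $N^*$ has at most $\lambda=4p\beta+8pW=O(p\beta)$ non-matching edges in a band.

*Edges within bands.* In each band, keep only the vertices within $2\lambda$ hops of a free vertex, and their mates. Elsewhere $N^*$ agrees with $\hat M$, and we output $\hat M$. Each remaining component has diameter $O(p\lambda)$, and $N^*$ matches it perfectly. The components work in parallel, each on its own edges.

Let $\omega$ be the original weight of $N^*$ in a component. By trying all powers of two, we may assume that we know $\bar\omega\ge1$ with $\omega\le\bar\omega\le\max\{1,2\omega\}$. Let $\epsilon=1/(8p^3)$. Give each non-matching edge the new weight
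$$\lceil w\Lambda/\bar\omega\rceil+\Gamma_0-\mathrm{Geom}(1/2),\qquad\text{where }\ \Lambda=2\lambda(\Gamma_0+1)/\epsilon .$$
Here $\Gamma_0=O(\log n)$ is chosen so that whp $\Gamma_0$ exceeds all the geometric variables. The new weights are then positive, so zero is a height function.

The new weight of $N^*$ is at most $\Lambda(\omega/\bar\omega+\epsilon/2)\le2\Lambda$. Hence every new optimum has original weight at most $\omega+\epsilon\bar\omega/2$. As weights are integers, its original weight is at most $(1+\epsilon)\omega$, also when $\omega=0$. Moreover, it has at most $2\Lambda$ non-matching edges. By Lemma 5.2, the union of all new optima has $O(\Lambda)$ non-matching edges in expectation.

Find this union by Lemma 2.1(b), with $q=O(p)$ and $J=2\Lambda$. If it has $O(\Lambda)$ edges, a leader collects them, together with the mates of their ends, and chooses an optimum. Otherwise we resample, at most $O(\log n)$ times. The time is $\tilde O(p^2\Lambda)=\tilde O(p^6\beta)=\tilde O(\ell)$.

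The output is a $2p$-solution. Its weight exceeds that of $N^*$ by at most $\epsilon\cdot8pW=W/p^2$, as required. ∎

We apply Lemmas 5.3 and 5.1, and accept the resulting matching $N$ only if $|M\setminus N|\le pL+W+W/p^2$. If $f(p)\le pL+W$, then whp $|M\setminus N|\le f(p)+W/p^2$, and $N$ is accepted. If $f(p)>pL+W$, any accepted $N$ satisfies the same inequality. This gives the next theorem.

**Theorem 5.4.** *Whp, in $\tilde O(\ell)$ rounds one can either find a matching $N$ with $|N|=|M|+p$ and $|M\setminus N|\le f(p)+W/p^2$, or correctly report that $f(p)>pL+W$.*

## 6 Computing a Maximum Matching

**Lemma 6.1.** *Let $p\ge C\log n$ and $p^{24}\le\ell\le n/p^{10}$. A matching of deficit at most $6n/\ell$ can be improved whp to one of deficit at most $3n/\ell$, in $\tilde O(n/p+D)$ rounds.*

**Proof.** Partition the graph by (T5), and discard the cut edges. With probability at least $1/2$, at most $2n/\ell$ edges are cut from the current matching and from a fixed maximum matching together. Assume this. Then the total deficit within the clusters is at most $k=8n/\ell$.

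Each cluster repeats the following while its own $L$ is at most $\ell$. It applies Theorem 5.4. If this returns a matching $N$, it adopts $N$. We call this a *fast iteration*. Otherwise it makes $p$ shortest augmentations by (T3), quitting early if $L$ exceeds $\ell$. We call this a *slow iteration*.

A cluster has at most $k/p$ fast iterations. Consider one of them. Dropping one path from an optimum shows that $f(p+1)\ge f(p)+L(M)$. Augmenting $N$ shows that $f(p+1)\le|M\setminus N|+L(N)$. Hence
$$L(N)\ge L(M)-W/p^2 .$$

In a complete slow iteration, the path lengths are nondecreasing, and their sum is at least $f(p)>pL+W$. So $L$ grows by more than $W/p$. Since $0\le L\le\ell$ at the start of every iteration, the number of slow iterations is at most
$$1+\frac pW\Big(\ell+\frac kp\cdot\frac W{p^2}\Big)=O(p^8+k/p^2).$$
A fast iteration takes $\tilde O(\ell)$ rounds, and a slow one takes $\tilde O(p\ell)$. The total is $\tilde O(k\ell/p+p^9\ell)=\tilde O(n/p)$.

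At the end, every augmenting path within a cluster is longer than $\ell$. So the total deficit within the clusters is at most $n/\ell$, and the deficit in $G$ is at most $3n/\ell$. We run $O(\log n)$ independent trials with this time limit, and keep the largest matching. ∎

Set $p=\lfloor(n/D)^{1/176}\rfloor$. If $p<C\log n$, we use the $\tilde O(n)$-round algorithm of [IKY24]. Otherwise the algorithm has three parts.

1. Apply (T4) with $\epsilon=p^{-24}$. This takes $\tilde O(p^{96})\le\tilde O(n/p)$ rounds, and leaves deficit at most $n/p^{24}$.
2. Apply Lemma 6.1 for $\ell=p^{24},2p^{24},4p^{24},\dots$, as long as $\ell\le n/p^{10}$. This takes $\tilde O(n/p)$ rounds, and leaves deficit at most $6p^{10}$.
3. Make the remaining augmentations by Theorem 4.4. Since $(n/D)^{1/16}\ge p^{11}$, each takes $\tilde O(n/p^{11})$ rounds, and together they take $\tilde O(n/p)$.

We conclude with our main result.

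**Theorem 6.2.** *Whp, a maximum matching of any $n$-vertex graph of hop-diameter $D$ can be computed in $\tilde O(n^{175/176}D^{1/176})$ rounds of the CONGEST model.*

## Appendix A: Some Proofs

**Proof of Lemma 2.2.** The provisional labels before time $T$ are at least $(T+1)/2$. They are exactly the labels that the vertices would receive at time $T$. So no label changes during a time step.

(a) We show by induction that before time $T$, every non-matching edge outside the blossoms has $d(u)+d(v)\ge T$. This is clear for $T=0$. When we pass from $T$ to $T+1$, inner labels grow by 1 and unreached labels by $1/2$. This settles the edges with an inner end or with two unreached ends.

Any other edge outside the blossoms has label sum greater than $T$ at the end of time $T$, since otherwise it would have caused a step. The excess is at least 1 if both ends are outer, and at least $1/2$ if one is unreached. This completes the induction.

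Labels inside a blossom never change. So $c\ge0$ on all non-matching edges. The equalities follow from the labeling rules, since the two tree edges at an inner vertex enter a blossom when it turns outer.

(b) The quantity $T-t(uv)$ counts the times $t<T$ at whose end $uv$ is inside a blossom. Sum $d(u)+d(v)=t(uv)+c(uv)$ over $N$ and over $M$, and subtract. This gives
$$d(N)-d(M)=T(|N|-|M|)+\sum_{t<T}\delta_t(N)+c(N\setminus M)-|M\setminus N|,$$
which is (2).

(c) Let $N$ arise by flipping an even path to $v$. Then $d(M)-d(N)=d(v)$, so by (2) the path has length at least $d(v)$.

Now let $x$ be outer. Flip the tree edges outside blossoms on the $F$-path from $x$ to its root, and use canonical matchings in the blossoms on this path. The resulting $N$ has $c(N\setminus M)=0$ and all $\delta_t(N)=0$. So $|M\setminus N|=d(x)$. Thus $M\oplus N$ is exactly an even path to $x$ of length $d(x)$. Its part up to the base $b$ is the corresponding path for $b$. The remaining part is the required path in the blossom.

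These arguments remain valid during time $T$. Hence a stop at time $\tau$ gives an augmenting path of length $\tau$, and there is no stop before time $L(M)$.

(d) A vertex made outer by a grow step has label at most $T/2$. One made outer by a bridge step has $d(v)+d(v')\le T$. A vertex that is not outer has $d(v)\ge(T+1)/2$ and $d(v)+d(v')=T+1$. Together with (c), this proves the first two claims. The third follows from (a).

(e) A matching edge with $j=\min\{e(a),e(a')\}\le T/2$ is reached at time $2j-1$ in every run. It chooses any edge from a neighbor $u$ with $e(u)=j-1$ for its grow step.

For each $\tau<T$, list the grow steps of time $\tau$, followed by the non-tree edges with $e(u)+e(v)=\tau$. By (a) and (c), the ends of these edges are outer by the end of time $\tau$. Call $a$ *late* if it turns from inner to outer at time $\tau$. That is, $a$ is the parent of $a'$, and $e(a)+e(a')=\tau+1$. A late vertex has label at least $(\tau+1)/2$, so a listed edge has at most one late end.

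List first the edges with no late end. Then list those with a late end $a$, in decreasing order of $e(a')$. Break ties by identifiers.

To see that this order is legal, complete time $\tau$ by any valid run. Consider the bridge that turns a late vertex $a$ outer. If it has no late end, it precedes all listed edges at $a$. Otherwise it is an edge $ua_1$, with $a_1\ne a$ late. Then $a'$ is an ancestor of $u$ or of the parent of $a_1$, or equals one of them. Both have label $e(a_1')-1$, and descendants of $a'$ have labels at least $e(a')$. So $e(a')<e(a_1')$, and again the bridge precedes all listed edges at $a$. By induction, every listed edge has two outer ends at its turn. ∎

**Proof of Lemma 3.3.** Flip the tree edges outside blossoms on the $F$-path from $x$ to its root. Each blossom on this path now has one *exit*, which is $x$ or its vertex that is matched outside. It suffices to match the rest of each such blossom perfectly. The component of $x$ in the symmetric difference with $M$ is then the desired path.

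We use only tree edges and bridges. Let $\mathcal L$ be the laminar family of all singletons and all past and present blossoms inside these blossoms. The children of a non-singleton member form an odd cycle.

Put $m=\sqrt{nS}$, and mark each vertex with probability $\min\{1,C\ln n/m\}$. Whp there are $\tilde O(n/m)$ marks. Also, every member of $\mathcal L$, or difference of two members, that contains no mark has at most $m$ vertices.

Call a member *critical* if it is a marked singleton or has at least two children that contain marks. There are $\tilde O(n/m)$ critical members. Each is found in $\tilde O(S)$ rounds, by a binary search for a rank at which the number of marked components drops.

For a critical $B$, let $B^+$ be the largest member with the same marks. It is a top-level blossom or a child of a critical member. The sets $B^+\setminus B$ are disjoint, and each has at most $m$ vertices.

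Contracting $B$ inside $B^+$ leaves a factor-critical graph with $O(m)$ edges. Hence each component $Q$ of $B^+\setminus B$ has a perfect matching. By parity, for each $y\in Q$ there is also a matching that covers $Q-y$ and exactly one vertex $\sigma(y)$ of $B$. Each component collects at a leader its own edges and its edges to $B$. The leader computes these matchings and distributes the values $\sigma(y)$. All components do so in parallel, in $O(m)$ rounds.

Now process the critical members from the top down. Let $y$ be the exit of $B^+$. The exit of $B$ is $y$ if $y\in B$, and is $\sigma(y)$ otherwise. In the odd cycle of $B$, remove the child that contains this exit, and match the other children in consecutive pairs. This determines the exits of all the children. It takes $\tilde O(S)$ rounds by (T1): on the remaining path of children, an edge is chosen exactly when it cuts off an odd number of vertices.

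Finally, the leaders install the matchings that fit the exits. The remaining sets are unmarked members with known exits. They are disjoint and connected, and each has at most $m$ vertices and $O(m)$ edges. They are collected and matched in parallel. The total time is $\tilde O(m+nS/m)=\tilde O(\sqrt{nS})$. ∎
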